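# The n-body problem has no new first integral expressible by meromorphic functions and quadratures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the planar or spatial problem of n ≥ 3 bodies with arbitrary positive masses. We prove that every first integral obtained from meromorphic functions by algebraic operations, quadratures and exponentials of quadratures is a function of the classical integrals. The same holds on each individual level of energy and angular momentum, with one necessary exception. In particular, the planar problem is not integrable at zero energy and zero angular momentum, the case left open by Maciejewski, Przybylska and Combot. The proof combines descent along a Liouvillian tower with a weak limit of invariant measures near free motion.

## 1. Introduction

### Previous results

Bruns [3] proved that the three-body problem has no algebraic first integral beyond the classical ones. Julliard-Tosel [7] gave a complete proof, valid for n bodies. Painlevé [10] treated integrals algebraic in the velocities, and Poincaré [11] treated integrals analytic in a small mass parameter.

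For transcendental integrals and fixed masses, the best results known to us are the following.

- The planar three-body problem has no complete set of meromorphic integrals (Tsygvintsev [13], Boucher–Weil [2]). It has no additional meromorphic integral near the parabolic Lagrange orbit, except possibly for three values of a mass parameter [14].
- Morales-Ruiz and Simon [9] exclude an additional meromorphic integral for three arbitrary masses. For four, five or six equal masses they bound the number of such integrals.
- For every n ≥ 3 and all positive masses, the planar problem is not completely integrable by meromorphic integrals (Combot [5]).
- Maciejewski, Przybylska and Combot [8] exclude complete rational integrability of the planar problem on each level (h,c) ≠ (0,0) of energy and angular momentum.

These results leave open whether the general n-body problem has *one* additional meromorphic integral. Even for three bodies, they do not exclude a single multivalued integral given by quadratures. We answer both questions, and we also treat the level (0,0).

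### Setting

Let n ≥ 3, d ∈ {2,3} and m₁,…,mₙ > 0. The dot product on ℂ^d is complex bilinear, a² means a·a, and q_ij = q_i − q_j. Put

$$E=\Big\{q\in(\mathbb C^d)^n:\ \sum m_iq_i=0\Big\},\qquad \langle q,q'\rangle=\sum m_i\,q_i\cdot q_i' .$$

Let N = dim E = d(n−1) and κ = dim 𝔰𝔬(d). As in [8], the phase space in the centre of mass frame is

$$M=\{(q,v,r):\ q,v\in E,\ \ r_{ij}^2=q_{ij}^2\neq0\ \ (i<j)\}.$$

Its symplectic form is Ω = ⟨dq ∧ dv⟩. We set

$$T=\tfrac12\langle v,v\rangle,\quad U=\sum_{i<j}\frac{g_{ij}}{r_{ij}},\quad H=T-U,\quad J=\sum m_i\,q_i\times v_i .$$

Newton's law is g_ij = m_i m_j. We allow any nonzero real g_ij, so Coulomb systems are included.

We write X_f = (∇_v f, −∇_q f), with gradients taken for ⟨ , ⟩, and {f,g} = X_f g. Thus [X_f, X_g] = X_{\{f,g\}}.

For h ∈ ℂ and c ∈ ℂ^κ, let V_{h,c} be the Zariski open part of {H = h, J = c} where dH and the components of dJ are independent and the inertia form R ↦ ⟨Rq,Rq⟩ on 𝔰𝔬(d,ℂ) is nondegenerate.

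This smooth variety is irreducible. Indeed, the polynomials q_ij² are squarefree and pairwise coprime, so the variety of pairs (q,r) is irreducible. Over each pair with nondegenerate inertia form, J = c fixes the component of v along 𝔰𝔬(d)q. Then H = h defines an irreducible quadric in the orthogonal complement, whose dimension is at least 3.

**Definition.** Let W be a smooth irreducible algebraic variety and Σ a proper closed analytic subset. Let O ⊂ W∖Σ be a connected open set on which some rational functions serve as coordinates. A meromorphic function on O is *Liouvillian on W* if it lies in the last field of a tower

$$\mathrm{Mer}(W\setminus\Sigma)=K_0\subset K_1\subset\dots\subset K_s\subset \mathrm{Mer}(O),\qquad K_{i+1}=K_i(y_i),$$

in which, for each i, either y_i is algebraic over K_i, or one of the forms dy_i and dy_i/y_i has coefficients in K_i.

The usual definition starts from rational functions. Ours starts from all meromorphic functions, and allows essential singularities along Σ.

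### New results

**Theorem 1.** *Let h and c be arbitrary, with (d,n,c) ≠ (3,3,0). Every Liouvillian function on V_{h,c} × ℂ that is annihilated by X_H + ∂_t is constant.*

The exception is necessary. Three bodies in space with zero angular momentum move in a fixed plane, and that plane is a first integral. The motion within it is covered by the case d = 2.

**Corollary 2.** *In the planar or spatial n-body problem with n ≥ 3 and any positive masses, every Liouvillian first integral, possibly depending on time, is functionally dependent on the classical integrals: energy, angular momentum, linear momentum and the centre of mass integrals.*

Theorem 1 also shows that the planar level (0,0) has no nonconstant rational first integral. This level is therefore not integrable in the sense of [8].

These results concern the complex phase space as a whole. They make no assertion about arbitrary analytic integrals defined only on the real phase space or only near one orbit.

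### Method and credits

The first step is the key idea of Zhang [15, Lemma 2.1], which extends work of Singer [12] and Christopher [4]. One moves a differential identity down a Liouvillian tower by expanding in the top generator and keeping the constant term. We use the Puiseux series form of this argument, due to Aziz, Christopher, Pantazi and Walcher [1]. It turns a Liouvillian integral into a finitely valued invariant field of hyperplanes.

The main work is to exclude such fields. Following Bruns, we rescale towards free motion. Following Ziglin [16], we continue solutions along loops in complex time. A meromorphic field need not have a limit under the rescaling, but the measures carried by its graph have a weak limit. This limit turns out to be invariant under too many unipotent maps, by a recurrence argument in the spirit of Furstenberg [6].

## 2. Descent

Write V = V_{h,c}. Let Z = 2q∂_q − v∂_v be the scaling field, and put

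$$\lambda=i_Z\Omega=2\langle q,dv\rangle+\langle v,dq\rangle .$$

Then dλ = Ω and L_{X_H}λ = d(H − ZH) = 3dH. Hence the flow preserves

$$\mathcal D=\ker dH\cap\ker dJ\cap\ker\lambda .$$

On V the form dλ has rank at least 2N − 2(κ+1) ≥ 4. Therefore λ|_V is nonzero almost everywhere, and

$$\lambda\wedge d\lambda\ne0\ \text{ on }V\text{ wherever }\lambda|_V\neq0. \tag{1}$$

An *invariant hyperplane field* is a measurable assignment of an unordered p-tuple of complex hyperplanes of 𝒟(z) to each z in a full measure set V′ ⊂ V, for some fixed p ≥ 1, with the following property. Suppose that the solution starting at z ∈ V′ continues along a closed loop in the time plane and arrives at z′ ∈ V′. Then the linearized flow carries the tuple at z to the tuple at z′.

**Theorem 3.** *If (d,n,c) ≠ (3,3,0), there is no invariant hyperplane field on V_{h,c}.*

We prove this in Sections 3–5. Here we deduce Theorem 1 and Corollary 2.

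Put Y = X_H + ∂_t on V × ℂ. Call a nonzero 1-form ω *adapted* if ω(Y) = 0 and ω ∧ dω = 0. Multiplication by a nonzero function preserves this property.

**Lemma 4.** *If Y has a nonconstant Liouvillian first integral F, then there is an adapted form with coefficients algebraic over K₀.*

*Proof.* The form dF is adapted and has coefficients in K_s. It suffices to pass from an adapted form ω over the algebraic closure of K_{i+1} = K_i(y) to one over the algebraic closure k of K_i. We may assume that y is transcendental over k.

The field of Puiseux series in y⁻¹ over k is algebraically closed. Each coordinate derivation ∂ of k(y) extends to it by

$$\partial\sum a_ey^e=\sum\Big(\partial a_e+e\,a_e\frac{\partial y}{y}\Big)y^e .$$

Here ∂y/y lies in k or in y⁻¹k, so ∂ does not raise the degree in y. Embed the algebraic closure of k(y) in this field. The embedding respects derivations, because derivations extend uniquely to algebraic extensions.

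Divide ω by one of its coefficients of largest degree. Then ω is the sum of a nonzero form ω₀ over k and terms of negative degree. Likewise dω is the sum of dω₀ and terms of negative degree. The constant terms of ω(Y) = 0 and ω ∧ dω = 0 show that ω₀ is adapted. ∎

*Proof of Theorem 1 from Theorem 3.* Suppose that a nonconstant integral exists. Take the form given by Lemma 4, and normalize one coefficient to be 1. Its coefficients lie in an extension of K₀ of some finite degree p.

Remove from (V × ℂ)∖Σ a proper analytic subset containing all relevant poles and the discriminant locus of a primitive element. On the remaining open set 𝒰 we obtain, locally, p holomorphic nowhere vanishing adapted forms. Analytic continuation permutes them. After translating time, we may assume that V × {0} meets 𝒰. The intersection then has full measure in V.

Let ω be one of these branches. Since ω(Y) = 0, its restriction ω′ to V × {0} is nowhere zero. Also ω′ ∧ dω′ = 0. By (1), ω′ is not proportional to λ on any open set. Hence ker ω′ ∩ 𝒟 is a hyperplane of 𝒟 almost everywhere.

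It remains to check invariance. Contracting ω ∧ dω = 0 with Y gives ω ∧ L_Yω = 0. Thus the local flow in 𝒰 preserves the tuple of kernels.

Now cover a time loop by a chain of discs on which a solution starting in 𝒰 is holomorphic. The times at which it lies in 𝒰 form a connected dense subset of each disc, since they are obtained by successively removing finitely many relatively closed discrete sets. Transport the tuple of kernels back to the initial point by the linearized flow. The result is locally constant on these subsets, hence constant along the chain.

The flow preserves 𝒟 and maps time slices to time slices. We have therefore constructed an invariant hyperplane field, contradicting Theorem 3. ∎

*Proof of Corollary 2.* Write the centre of mass as a + tb. The full extended phase space becomes M × ℂ^{2d} × ℂ, with coordinates (z,a,b,t) and vector field X_H + ∂_t.

The relations defining a Liouvillian integral F and its tower involve finitely many functions. Shrink O so that these functions are holomorphic and all denominators and leading coefficients are nowhere zero. Arrange also that, on O, the map (H,J,a,b) is a submersion, J ≠ 0, and the inertia form is nondegenerate.

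The relations then restrict to each level of (H,J,a,b) meeting O. They show that the restriction of F is, locally, a Liouvillian function on V_{h,c} × ℂ. By Theorem 1, dF vanishes along every such level. ∎

## 3. A suitable free motion

We now work on P = E × E. A point z = (x,v) represents the free motion x + tv. Put

$$\mathcal D_0=\ker dT\cap\ker dJ\cap\ker\lambda,$$

$$Q_{ij}(t)=(x_{ij}+tv_{ij})^2,\qquad \Delta_{ij}=x_{ij}^2v_{ij}^2-(x_{ij}\cdot v_{ij})^2 .$$

Consider the following open conditions.

**(a)** All v_ij² are nonzero. For distinct i,j,k, the vectors v_ij and v_ik span a nondegenerate plane.

**(b)** The v_i span a space of dimension min(d, n−1).

**(c)** The polynomial ∏_{i<j} Q_ij has simple nonzero roots, and the inertia form of x is nondegenerate.

Near a point satisfying them, choose holomorphic square roots s_ij = s_ji of v_ij². Choose also nonzero vectors e_ij^± = e_ji^± orthogonal to v_ij and holomorphic in v. For d = 2 we take e_ij^+ = e_ij^−. For d = 3 we take them on the two isotropic lines of the plane v_ij^⊥. In both cases they span v_ij^⊥, and

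$$\Delta_{ij}=(\text{a nowhere zero function of }v)\,(e_{ij}^+\cdot x_{ij})(e_{ij}^-\cdot x_{ij}). \tag{2}$$

By (c), Δ_ij ≠ 0. For distinct i,j,k define

$$\xi^\pm_{ijk}=\frac{\sqrt{-1}\;e^\pm_{ij}\cdot v_{ik}}{s_{ik}^3\;e^\pm_{ij}\cdot x_{ij}} .$$

The numerator is nonzero by (a); for d = 3, note that a normal to a nondegenerate plane is not isotropic. The choice of signs of the s_ij will play no role.

**Lemma 5.** *Assume (d,n,c) ≠ (3,3,0). There is a point z₀ with T = 0 and J = c at which (a), (b), (c) hold, the forms dT, dJ, λ are independent, and:*

**(d)** *for all distinct i,j,k, the numbers ξ^± = ξ^±_{ijk} are not real, and the forms dξ^± do not vanish on 𝒟₀. If d = 3, then ξ⁻ differs from ξ⁺ and from its complex conjugate.*

*Proof. Step 1: the level.* The quadric {T = 0} ⊂ E is irreducible. Let 𝒬 be its Zariski open subset defined by (a). Step 2 will show that 𝒬 is nonempty.

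Let v ∈ 𝒬, and suppose (τ + R)v = 0 with τ ∈ ℂ and R ∈ 𝔰𝔬(d). Then τv_ij² = 0, so τ = 0. Now R kills a plane, so R = 0.

The components of J are the functions ⟨x,Rv⟩, and λ(δx,0) = ⟨δx,v⟩. It follows that dT, dJ, λ are independent, and that

$$\mathcal A=\{(x,v):\ v\in\mathcal Q,\ J=c\}$$

is an affine bundle over 𝒬. In particular, 𝒜 is smooth and irreducible.

*Step 2: conditions (a)–(c).* Choose real planar points (a_i,b_i) with centre of mass zero such that no two of the differences indexed by i < j are parallel. After a linear change of coordinates,

$$\sum m_ia_i^2=\sum m_ib_i^2=1,\qquad\sum m_ia_ib_i=0 .$$

After a further generic rotation, the numbers |b_ij/a_ij| are finite, pairwise distinct, and different from 0, 1 and 2. Put

$$v_i^*=(a_i,\sqrt{-1}\,b_i),\qquad x_i^*=(2a_i,\sqrt{-1}\,b_i),$$

with third coordinate zero if d = 3. Then v\* ∈ 𝒬 and J(x\*,v\*) = 0.

The roots of Q_ij are given by (t+2)/(t+1) = ±b_ij/a_ij. The inertia form of x\* is (3) if d = 2 and diag(−1,4,3) if d = 3. So (c) holds at (x\*,v\*).

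On 𝒬, condition (c) is the nonvanishing of a polynomial homogeneous in x. Choose x′ with J(x′,v\*) = c. Then (c) holds at (x′ + τx\*, v\*) ∈ 𝒜 for large τ, and hence generically on 𝒜.

Condition (b) follows from (a) unless d = 3 and n ≥ 4. In that case take three orthonormal centred real configurations (a_i), (b_i), (f_i) on the line. The vector v_i = (a_i, b_i, √−2 f_i) satisfies T = 0 and (b). So (b) also holds generically on 𝒜.

*Step 3: a linear functional.* Assume (a) and (b), and let e ≠ 0 be orthogonal to v_ij. We claim that δx ↦ e·δx_ij is nonzero on {δx : (δx,0) ∈ 𝒟₀}, unless n = d = 3 and e is normal to the plane of the velocities.

This functional is ⟨w,·⟩, where w_i = e/m_i, w_j = −e/m_j, and all other w_l vanish. If it is zero on the stated space, then w = (τ + R)v for some τ and R. Since w_ij·v_ij = 0, we have τ = 0.

Thus R ≠ 0, and R kills every v_l with l ≠ i,j. It therefore kills m_iv_i + m_jv_j too. As dim ker R = d − 2, the velocities span at most d − 1 dimensions. By (b), n = d = 3. If k is the third index, R is a multiple of u ↦ v_k × u. So e is parallel to v_k × v_ij, which proves the claim.

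The vectors e_ij^± are never exceptional, because for d = 3 they are isotropic. Hence dξ^± ≠ 0 on 𝒟₀.

*Step 4: separating ξ⁺ and ξ⁻.* Let d = 3. The equality ξ⁺_{ijk} = ξ⁻_{ijk} means that x_ij lies in the plane spanned by v_ij and v_ik.

If n ≥ 4, this fails generically on 𝒜, by Step 3 with e normal to that plane. If n = 3, then

$$v_k\cdot c=v_k\cdot J=m_i\det(x_{ij},v_i,v_k),$$

and v_i, v_k span the same plane. Since c ≠ 0, we have v_k·c ≠ 0 for generic v ∈ 𝒬. So the equality again fails generically.

Finally, for either value of d, the ξ^± are nonconstant local holomorphic functions on 𝒜. The conditions that ξ^± be real, or that ξ⁻ be conjugate to ξ⁺, therefore define closed nowhere dense sets. Choose z₀ outside them. ∎

Fix z₀ and a small ball 𝔅 ⊂ P around it, on which all these open conditions hold. We will shrink 𝔅 finitely many times.

**Lemma 6.** *At every point of 𝔅, the Hamiltonian vectors X_ξ of the functions ξ = ξ^±_{ijk} span 𝒟₀.*

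*Proof.* Let 𝒮 be the span of X_T = (v,0), of Z, and of the rotations (Rx,Rv). Its Ω-orthogonal is 𝒟₀. So we must show that 𝒮 is the common kernel of the forms dξ.

Each ξ is invariant under free motion, scaling and small rotations. Hence 𝒮 lies in the common kernel.

Conversely, let (δx,δv) lie in the common kernel. Since e_ij^±·v_ik = e_ij^±·v_jk,

$$\xi^\pm_{ijk}/\xi^\pm_{jik}=-(s_{jk}/s_{ik})^3 .$$

Thus δs_ij/s_ij is the same for all pairs. After subtracting a multiple of Z, we have v_ij·δv_ij = 0 for all i,j. By polarization,

$$v_{i1}\cdot\delta v_{j1}+\delta v_{i1}\cdot v_{j1}=0\qquad\text{for all }i,j.$$

If the v_{i1} span ℂ^d, these identities show that v_{i1} ↦ δv_{i1} defines a skew linear map R. Otherwise n = d = 3. In that case, extend the map by sending a normal u of the velocity plane to the vector Ru of that plane satisfying Ru·v_{i1} = −u·δv_{i1}. Again R is skew.

In both cases δv = Rv. After subtracting a rotation, we may assume δv = 0.

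Now dξ^±_{ijk} = 0 gives e_ij^±·δx_ij = 0, so δx_ij = τ_ij v_ij for some scalars τ_ij. Summing around a triangle and using (a) gives τ_ij = τ_jk = τ_ki. Hence δx is a multiple of v. ∎

## 4. Loops in complex time

Fix branches of the r_ij on 𝔅, so that 𝔅 is identified with an open subset of M. Consider H_ε = T − εU for small ε.

Let γ be a loop based at t = 0 that avoids the roots of the Q_ij for all z ∈ 𝔅. Call γ *admissible* if each r_ij(t) = √Q_ij(t) returns to its initial branch.

For such a loop, continuation of the solutions of H_ε defines a map Φ_γ^ε. On each relatively compact part of 𝔅 it is defined for small ε, is holomorphic in (z,ε), and equals the identity at ε = 0. It preserves Ω, H_ε and J.

In the variables x = q − tv and v, the motion has Hamiltonian εW_t, where W_t(x,v) = −U(x+tv). For any path γ, with the branches continued along it, put

$$A_\gamma=\int_\gamma W_t\,dt,\qquad B_\gamma=\frac12\iint_{t_1\prec t_2}\{W_{t_1},W_{t_2}\}\,dt_1\,dt_2 ,$$

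where ≺ is the order along γ. These integrals depend only on the homotopy class of γ. Two steps of Picard iteration give, for admissible γ and holomorphic f,

$$f\circ\Phi^\varepsilon_\gamma=f+\varepsilon X_{A_\gamma}f+\varepsilon^2\big(\tfrac12X_{A_\gamma}^2+X_{B_\gamma}\big)f+O(\varepsilon^3). \tag{3}$$

Reversing a path changes the signs of A and B. For γ followed by γ′,

$$A_{\gamma\gamma'}=A_\gamma+A_{\gamma'},\qquad B_{\gamma\gamma'}=B_\gamma+B_{\gamma'}+\tfrac12\{A_\gamma,A_{\gamma'}\}. \tag{4}$$

Call F a *leading Hamiltonian* if Φ_γ^ε = id + ε^a X_F + O(ε^{a+1}) for some admissible γ and some a ≥ 1. Let 𝔤 be the **real** Lie algebra generated by the leading Hamiltonians.

**Lemma 7.** *For all distinct i,j,k and all l ≥ 2, the algebra 𝔤 contains*

$$F_l=\frac{(\xi^+_{ijk})^l+(\xi^-_{ijk})^l}{s_{ij}} .$$

*Proof. The loops.* Take ρ₀ > 0 larger than the moduli of all the roots, and a path η from 0 to ρ₀ avoiding them. For each pair θ, choose the sign of s_θ so that the branch reached along η satisfies r_θ(t) = s_θt + O(1) on |t| ≥ ρ₀. Put

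$$K_\theta=-2\pi\sqrt{-1}\,g_\theta/s_\theta .$$

These functions depend only on v, so they Poisson commute.

Let σ_θ be a lasso based at ρ₀ that encircles one root of Q_θ and no other root of any Q_ij. By (c), it exists once 𝔅 is small enough. It changes the sign of r_θ only. For θ′ ≠ θ, it is contractible in the complement of the roots of Q_θ′.

Put α = {i,j} and β = {i,k}. For a,b ∈ {0,1} and ρ ≥ ρ₀, define

$$\eta_{ab}=\eta\,\sigma_\alpha^a\sigma_\beta^b\,[\rho_0,\rho],\qquad \gamma_{ab}=\eta_{ab}\,C_\rho\,\eta_{ab}^{-1},$$

where C_ρ is the positively oriented circle |t| = ρ. The loop γ_ab is admissible, and its homotopy class does not depend on ρ.

*First order.* The residue at infinity gives

$$A_{ab}:=A_{\gamma_{ab}}=(-1)^aK_\alpha+(-1)^bK_\beta+\sum_{\theta\ne\alpha,\beta}K_\theta .$$

The loop γ₀₀γ₀₁⁻¹ therefore has A = 2K_β. Hence K_β ∈ 𝔤.

*Second order.* The loop γ = γ₀₀γ₁₀⁻¹γ₁₁γ₀₁⁻¹ has A_γ = 0. By (3), B_γ ∈ 𝔤. Since the A_ab commute, (4) gives

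$$B_\gamma=\sum_{a,b}(-1)^{a+b}B_{\gamma_{ab}},\qquad B_{\gamma_{ab}}=B_{C_\rho}+\{A_{\eta_{ab}},A_{ab}\}.$$

Let ρ → ∞. The following estimates are locally uniform in z, so by Cauchy's inequalities they also hold for z-derivatives.

On C_ρ, each branch of W_t has the form w(v)/t + O(ρ⁻²). Functions of v commute, so {W_{t₁},W_{t₂}} = O(ρ⁻³). Hence B_{C_ρ} = O(ρ⁻¹).

Write A_{η_ab} = Σ_θ S_θ, where S_θ = −g_θ∫_{η_ab} dt/r_θ. The term S_α = S_α^a depends only on a, and S_β = S_β^b depends only on b. The other terms depend on neither. The alternating sum kills every term independent of a or of b. Therefore

$$B_\gamma=2\{S_\alpha^0-S_\alpha^1,K_\beta\}+2\{S_\beta^0-S_\beta^1,K_\alpha\}+O(\rho^{-1}). \tag{5}$$

Let t\* be the root encircled by σ_α. Collapsing the lasso onto its tail gives

$$S_\alpha^0-S_\alpha^1=-2g_\alpha\int_{t^*}^{\rho}\frac{dt}{r_\alpha}.$$

A primitive of 1/r_α is s_α⁻¹ log u, where u = s_αr_α + s_α²t + x_ij·v_ij. We have u(t\*)² = −Δ_α and u(ρ) = 2s_α²ρ(1 + O(ρ⁻¹)). Thus

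$$S_\alpha^0-S_\alpha^1=\frac{g_\alpha}{s_\alpha}\log\Delta_\alpha+(\text{a function of }v\text{ and }\rho)+O(\rho^{-1}).$$

The same holds for β. With D_θ = X_{K_θ}, the limit of (5) is

$$B_\gamma=-\frac{2g_\alpha}{s_\alpha}D_\beta\log\Delta_\alpha-\frac{2g_\beta}{s_\beta}D_\alpha\log\Delta_\beta . \tag{6}$$

*Brackets.* The field D_β annihilates functions of v and commutes with D_α. It moves x_ik parallel to v_ik, so D_βΔ_β = 0. Hence D_β annihilates the second term of (6).

Moreover,

$$D_\beta x_{ij}=\chi\sqrt{-1}\,v_{ik}/s_{ik}^3,\qquad \chi=2\pi g_{ik}/m_i\in\mathbb R\setminus\{0\}.$$

Consequently D_β log(e_ij^±·x_ij) = χξ^±_{ijk} and D_βξ^±_{ijk} = −χ(ξ^±_{ijk})². By (2) and (6), for l ≥ 2 the function D_β^{l−1}B_γ is a nonzero real multiple of F_l. It belongs to 𝔤 because D_β = {K_β,·}. ∎

## 5. Proof of Theorem 3

Suppose that V_{h,c} carries an invariant hyperplane field.

### Step 1: rescaling

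For ε > 0, consider the map

$$(q,v,r)\mapsto(q/\varepsilon,\ \varepsilon v,\ r/\varepsilon).$$

It preserves Ω, λ and J, and it pulls H_ε back to ε²H. Hence it carries solutions of H to solutions of H_ε, up to a constant rescaling of time. Put

$$V_\varepsilon=\{z\in\mathfrak B:\ H_\varepsilon=\varepsilon^2h,\ J=c\},\qquad \mathcal D_\varepsilon=\ker dH_\varepsilon\cap\ker dJ\cap\ker\lambda .$$

After shrinking 𝔅, the forms dH_ε, dJ, λ are independent on 𝔅 for all small ε ≥ 0. So the manifolds V_ε and the bundles 𝒟_ε depend smoothly on ε. Also z₀ ∈ V₀.

For ε > 0, V_ε is the image of an open subset of V_{h,c}. We thus obtain hyperplanes Π₁(z),…,Π_p(z) ⊂ 𝒟_ε(z) for almost every z ∈ V_ε. Their tuple is invariant under every Φ_γ^ε.

### Step 2: a limit measure

Let Θ_ε be the holomorphic volume form on V_ε obtained by dividing Ω^N by dH_ε and the components of dJ. Let μ_ε = |Θ_ε|², viewed as a measure on 𝔅. The maps Φ_γ^ε preserve μ_ε. As ε → 0, the measures μ_ε converge to μ₀ ≠ 0 against continuous functions of compact support.

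Let Gr be the Grassmannian of complex subspaces of P of dimension rank 𝒟₀ − 1. Define measures on 𝔾 = 𝔅 × Gr by

$$\int\psi\,d\nu_\varepsilon=\int_{V_\varepsilon}\frac1p\sum_{b=1}^p\psi\big(z,\Pi_b(z)\big)\,d\mu_\varepsilon(z).$$

Since Gr is compact, ν_ε converges along some sequence ε → 0 to a Radon measure ν whose projection to 𝔅 is μ₀. In particular ν ≠ 0, and

$$\operatorname{supp}\nu\subset\{(z,\Pi):\ z\in V_0,\ \Pi\text{ is a hyperplane of }\mathcal D_0(z)\}. \tag{7}$$

Local biholomorphisms of 𝔅 lift to 𝔾 through their derivatives. A holomorphic vector field X lifts, through its real-time flow, to a real vector field X̂. Lifting is ℝ-linear and respects brackets. The value of X̂ at (z,Π) depends only on Π and the 1-jet of X at z.

We claim that

$$\int\widehat X_F\psi\,d\nu=0\qquad\text{for all }F\in\mathfrak g,\ \psi\in C_c^\infty(\mathbb G). \tag{8}$$

First let F be a leading Hamiltonian, with loop γ and exponent a. Choose a ball 𝔅′ ⋐ 𝔅 containing the projection of supp ψ. For small ε, the map Φ_γ^ε is injective on 𝔅′, and its image lies in 𝔅 and contains that projection. Invariance of μ_ε and of the hyperplanes gives

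$$0=\varepsilon^{-a}\int_{\mathfrak B'\times \mathrm{Gr}}\big(\psi\circ\widehat\Phi_\gamma^\varepsilon-\psi\big)\,d\nu_\varepsilon=\int\widehat X_F\psi\,d\nu_\varepsilon+O(\varepsilon).$$

The error estimate uses only that ν_ε(𝔅′ × Gr) is bounded. It needs no regularity of the hyperplanes. Passing to the limit proves (8) for this F.

The functions F satisfying (8) form a real vector space. This space is closed under brackets, because X̂_Fψ is again a test function. This proves (8).

### Step 3: unipotent maps of the fibres

Fix distinct i,j,k. Let ξ be one of ξ^±_{ijk}, and let ξ′ be the other. For z ∈ 𝔅 define the real polynomial

$$\varphi_z(y)=y^2\,\big[(y-\xi(z))(y-\overline{\xi(z)})\big]^2\,\big[(y-\xi'(z))(y-\overline{\xi'(z)})\big]^3 .$$

If d = 2, then ξ′ = ξ and we omit the last factor. Write φ_z(y) = Σ_{l≥2} f_l(z)y^l. The finitely many f_l are smooth real functions on 𝔅.

For fixed z, consider the holomorphic function

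$$G_z=\sum_l f_l(z)F_l=\frac{\varphi_z(\xi)+\varphi_z(\xi')}{s_{ij}} .$$

By (d), ξ(z) is a root of φ_z of order exactly two. If d = 3, then ξ′(z) is a root of order three. So the Taylor expansion of G_z at z is

$$G_z=\tfrac12\,b(z)\,\big(\xi-\xi(z)\big)^2+\text{terms of order at least }3,\qquad b(z)\neq0 .$$

Thus X_{G_z} vanishes at z, and its linear part there is

$$\Lambda_z(u)=b(z)\,d\xi(u)\,X_\xi(z).$$

Since dξ(X_ξ) = 0, we have Λ_z² = 0.

The vanishing of X_{G_z} at z, for every z, says that the real vector field Σ f_l X_{F_l} is identically zero on 𝔅. Each X_{F_l} preserves Lebesgue measure on 𝔅. Taking divergences therefore gives Σ X_{F_l}f_l = 0.

Put Ξ = Σ f_l X̂_{F_l}. By the last identity, Lemma 7 and (8), every test function ψ satisfies

$$\int\Xi\psi\,d\nu=\sum_l\int\widehat X_{F_l}(f_l\psi)\,d\nu=0 .$$

On the fibre over z, the field Ξ agrees with the lift of X_{G_z}. Its flow is therefore complete and is given by

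$$(z,\Pi)\mapsto\big(z,(1+\tau\Lambda_z)\Pi\big),\qquad\tau\in\mathbb R .$$

The preceding identity shows that this flow preserves ν.

### Step 4: the contradiction

For each compact C ⊂ 𝔅, the set C × Gr is invariant under this flow and has finite measure. By Poincaré's recurrence theorem, ν-almost every point is recurrent.

Each orbit is polynomial in τ in Plücker coordinates, so it converges as τ → ∞. A recurrent point with a convergent orbit is fixed. Hence Λ_zΠ ⊂ Π for ν-almost every (z,Π).

Take such a point in the support of ν. We show that X_ξ(z) ∈ Π.

- If dξ is nonzero on Π, then Λ_zΠ = ℂX_ξ(z), and the assertion follows.
- If dξ vanishes on Π, then (7) and (d) give Π = 𝒟₀(z) ∩ ker dξ. This space contains X_ξ(z), by Lemma 6 and the identity dξ(X_ξ) = 0.

There are only finitely many functions ξ^±_{ijk}. So for ν-almost every (z,Π), the hyperplane Π contains all their Hamiltonian vectors. By Lemma 6 these vectors span 𝒟₀(z). This contradicts (7), since ν ≠ 0.

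Theorem 3 follows, and with it Theorem 1 and Corollary 2. ∎
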